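\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Hyperbolicity of general hypersurfaces of linear degree in projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M\subset\PP^N$ be a projective variety of dimension $n$. We prove that a general hypersurface section of large degree $d\geq(2+\epsilon)n$ is hyperbolic and has hyperbolically embedded complement. Outside a set of equations of codimension of order $d^2$, all entire curves in the section or its complement are algebraic. When $M$ is cut out by equations of degree at most $d$, we obtain the bounds $d\geq 2n-2$ and $d\geq 2n+1$, and we bound the codimension of the Zariski closure of the nonhyperbolic locus. These last bounds are all optimal for $M=\PP^n$. The meaning of ``large'' is independent of $M$, $n$ and $N$.
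\end{abstract}

\section{Introduction}
In this paper we study entire curves in hypersurface sections of a projective variety, and in their complements. The idea is to count auxiliary polynomials on the Zariski closure of the jets of the entire curves themselves. The count sees only the dimension of that closure, so the singularities and the canonical class of the ambient variety play no role.

An entire curve is a nonconstant holomorphic map from $\CC$. By Brody's theorem, a projective variety is Kobayashi hyperbolic exactly when it contains none. Throughout, \emph{general} means in a nonempty Zariski open set.

\begin{conjecture}[Kobayashi Conjecture, sharp form]
\label{conj}
A general hypersurface of degree $d$ in $\PP^n$ is hyperbolic if $n\geq4$ and $d\geq 2n-2$. For every $n$, its complement is hyperbolically embedded if $d\geq 2n+1$.
\end{conjecture}

Lines show that neither bound can be lowered. Hyperbolicity in high degree is due to Siu \cite{Siu}, Brotbek \cite{Br}, and Brotbek and Deng \cite{BD}. Riedl and Yang \cite{RY} deduce it from results on the Green--Griffiths--Lang Conjecture, with a superexponential bound. Using their technique, B\'erczi and Kirwan \cite{BK} obtain a bound of order $n^4$; see also \cite{Cad}. For an arbitrary smooth ambient variety, Demailly \cite{D2} gives a bound of about $(en)^{2n}$.

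Guo, Hou and Xie \cite{GHX1} recently reached the degrees $2n-2$ and $2n+1$ for \emph{almost every} hypersurface in $\PP^n$ when $n$ is large. Their extensions to smaller $n$ are described in \cite[Section 1]{GHX3}. They show that the two exceptional sets have real Hausdorff codimensions $2(d-2n+3)$ and $2(d-2n)$, and they ask whether hyperbolicity holds on a Zariski open set. They settle general surfaces in $\PP^3$ and complements of general plane curves in \cite{GHX2}.

Our first result answers their question and gives the same codimensions for the Zariski closures, in a much wider class of ambient varieties. Let $M\subset\PP^N$ be an irreducible, possibly singular, projective variety of dimension $n\geq1$. Let $S_d$ be the space of forms of degree $d$ on $\PP^N$. For $F\in S_d$ put
\[ X_F=M\cap\{F=0\},\qquad U_F=M\setminus X_F .\]

\begin{theorem}
\label{thm-sharp}
There is an absolute constant $d_0$ with the following property. Suppose that $d\geq\max(d_0,2n-2)$ and that $M$ is cut out set-theoretically by equations of degree at most $d$.
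\begin{enumerate}
\item The forms $F$ for which $X_F$ is not hyperbolic lie in a closed algebraic subset of $S_d$ of codimension at least $d-2n+3$.
\item The forms $F$ for which $U_F$ is not hyperbolically embedded in $M$ lie in a closed algebraic subset of codimension at least $d-2n$.
\end{enumerate}
In particular, a general $X_F$ is hyperbolic, and a general $U_F$ is hyperbolically embedded if $d\geq2n+1$.
\end{theorem}

For $M=\PP^n$ and $n$ large, the Hausdorff codimensions above show that both estimates are equalities. Our second result has no hypothesis on $M$. It also applies to a far larger set of equations.

\begin{theorem}
\label{thm-any}
For every $\epsilon>0$ there are $d_0$ and $\kappa>0$, depending only on $\epsilon$, such that the following hold for every $M$ and every $d\geq\max(d_0,(2+\epsilon)n)$.
\begin{enumerate}
\item For $F$ outside a closed algebraic subset of codimension at least $\kappa d^2$, every entire curve in $X_F$ or $U_F$ lies on an algebraic curve of degree at most $d^N$.
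\item For $F$ outside a closed algebraic subset of codimension at least $d-2n-4>0$, the variety $X_F$ is hyperbolic and $U_F$ is hyperbolically embedded in $M$.
\end{enumerate}
\end{theorem}

The order $d^2$ is optimal, as hypersurfaces containing a plane show. We do not prove all of Conjecture \ref{conj}. The finitely many pairs $(n,d)$ with $d<d_0$ escape our method, and we have not computed $d_0$. We are also unable to remove the hypothesis on the equations of $M$ from Theorem \ref{thm-sharp}.

Several ideas come from earlier work. We bound in two ways the degree of a moving space of functionals on forms that contains evaluation at the curve. This is the strategy of \cite{GHX1}, where a Wronskian is also used for one of the bounds, and it goes back to Clemens \cite{Cl}, Ein \cite{Ein} and Voisin \cite{V}. In \cite{GHX1} the space comes from a volume estimate. Here it comes from the leading term of an auxiliary polynomial, which is why the exceptional set is algebraic. The harmonic sums in our count are those of Demailly's existence theorem for jet differentials \cite{D1}. The passage from a tensor to a subspace is a form of the tensor product theorem for semistability, as in \cite{FW,To,BC}.

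Section \ref{sec-degrees} collects facts about degrees of bundles along an entire curve. Section \ref{sec-technique} contains the main construction. We deduce Theorem \ref{thm-any} in Section \ref{sec-hyp} and Theorem \ref{thm-sharp} in Section \ref{sec-lines}.

\section{Degrees}
\label{sec-degrees}
Let $f:\CC\to\PP^N$ be an entire curve with characteristic function $T(r)$. Replacing $f$ by $f\circ\exp$, we always assume $T(r)/\log r\to\infty$. Limits in $r$ are taken along a fixed ultrafilter on $[1,\infty)$ that contains the complement of every set of finite measure. Let $\KK$ be the field of meromorphic functions $g$ with $\lim T(r,g)/T(r)<\infty$. By the lemma on the logarithmic derivative, $m(r,g^{(j)}/g)=o(T(r))$ for $g\in\KK^*$, and $\KK$ is closed under differentiation. A point $p$ of a projective space over $\KK$ has height $h(p)=\lim T(r,p)/T(r)$.

A \emph{bundle} is a $\KK$-vector space obtained from constant spaces $\CC^m\otimes\KK$ by taking subspaces, quotients, duals and tensor operations. It determines a Hermitian holomorphic vector bundle on $\CC$, and we set
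\[ \deg E=\lim\frac1{T(r)}\int_1^r\frac{dt}{t}\int_{|z|<t}c_1(E). \]
Degrees are additive in exact sequences. If $E$ is a subspace of a constant space, then $-\deg E$ is the height of its Pl\"ucker point, so $\deg E=\deg E^\perp\leq0$. The line $\OO(-1)$ spanned by $f$ has degree $-1$.

A $\KK$-linear map $\phi$ of bundles is \emph{bounded} if it is holomorphic on $\CC$ and the mean of $\log^+\|\phi\|$ on $|z|=r$ is $o(T(r))$. Constant multilinear maps induce bounded maps on subspaces and quotients. By Jensen's formula, a bounded map $E\to E'$ that is bijective over $\KK$ forces $\deg E\leq\deg E'$.

We write $\mu_{\min}(E)\geq-\delta$ if every quotient of $E$ has degree at least $-\delta$ times its dimension. Equivalently, $\deg G\leq\delta\dim G$ for every $G\subset E^*$. This property passes to extensions and to targets of bounded surjections.

For $E\subset\KK^m$, let $E^{(j)}$ be the span of the derivatives of order at most $j$ of the elements of $E$.

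\begin{lemma}
\label{lem-der}
For $j\geq1$, the $j$th derivative induces a bounded linear surjection $E\to E^{(j)}/E^{(j-1)}$.
\end{lemma}
\begin{proof}
The map is linear by the Leibniz rule, and it is clearly holomorphic and surjective. At a point $z$, use the chart of the Grassmannian given by the largest Pl\"ucker coordinate. It provides a frame of $E$ whose nonconstant entries are, up to sign, ratios $g$ of Pl\"ucker coordinates with $|g(z)|\leq1$. Then $|g^{(j)}(z)|\leq|(g^{(j)}/g)(z)|$, and the lemma on the logarithmic derivative applies.
\end{proof}

A \emph{random subspace} of $E$ is a finitely supported probability distribution on the subspaces of $E$. We write $\EE$ for expectation.

\begin{lemma}
\label{lem-tensor}
Let $\Lambda$ be a bundle of rank one, and let $\theta:\Lambda\to\bigotimes_l\bigwedge^{b_l}E_l$ be nonzero and bounded. There are random subspaces $G_l\subset E_l$ with
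\[ \EE\dim G_l=b_l,\qquad \sum_l\EE\deg G_l\geq\deg\Lambda .\]
Suppose also that all $b_l=1$, and that $\theta$ is a sum of tensors each having at least $t$ factors in given subspaces $O_l\subset E_l$. Then $\sum_l\EE\dim(G_l\cap O_l)\geq t$.
\end{lemma}
\begin{proof}
We apply Kempf's theorem on optimal destabilizing flags \cite{Ke} and its complement by Ramanan and Ramanathan \cite[Proposition 1.12]{RR} to the group $\prod GL(E_l)$. They give flags $0=E_{l,0}\subset E_{l,1}\subset\cdots\subset E_l$ over $\KK$ and rational weights $\beta_{l,1}>\beta_{l,2}>\cdots$ with the following property. Let $\theta_0$ be the leading term of $\theta$ for the induced weight filtration. There is a homogeneous polynomial $P$ of degree $\nu>0$ on the graded piece containing $\theta_0$ such that $P(\theta_0)\neq0$ and
\[ P(g\,\cdot)=\prod_{l,i}\det(g_{l,i})^{\nu\beta_{l,i}}P(\cdot)\quad\text{for } g\in\prod_{l,i}GL(E_{l,i}/E_{l,i-1}). \]
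We may take $P$ to have rational coefficients in adapted bases.

Each monomial of $P$ has torus weight $\nu\beta$. Hence $0\leq\beta_{l,i}\leq1$ and $\sum_i\beta_{l,i}\dim(E_{l,i}/E_{l,i-1})=b_l$. Moreover, $P(\theta_0)$ is a nonzero bounded map from $\Lambda^\nu$ to $\bigotimes\det(E_{l,i}/E_{l,i-1})^{\nu\beta_{l,i}}$. Therefore
\[ \deg\Lambda\leq\sum_{l,i}\beta_{l,i}\deg(E_{l,i}/E_{l,i-1}). \]
Let $G_l$ be $E_{l,i}$ with probability $\beta_{l,i}-\beta_{l,i+1}$, where the weight after the last is $0$, and let $G_l$ be zero otherwise. Summation by parts proves the first statement.

For the second, choose a basis of each $E_l$ adapted to both the flag and $O_l$. Some monomial of $P$ is nonzero at $\theta_0$, and each of its $\nu$ variables involves at least $t$ basis vectors from the $O_l$. So the weights of the basis vectors in the $O_l$ add up to at least $t$. This sum is $\sum\EE\dim(G_l\cap O_l)$.
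\end{proof}

Let $H(e)$ be the Hilbert function of the Zariski closure of $f$. Let $P_0(e)\subset S_e^*\otimes\KK$ be the line spanned by evaluation at $f$, and put $P_j(e)=P_0(e)^{(j)}$. The Wronskian criterion gives $\dim P_j(e)=j+1$ for $j<H(e)$. In that range, Lemma \ref{lem-der} gives $\deg P_j(e)\geq-e(j+1)$.

We say that $f$ has \emph{type $(D,b,c)$} if there is a random subspace $W\subset S_D^*\otimes\KK$, always containing $P_0(D)$, with
\[ \EE\dim W\leq b,\qquad\EE\deg W\geq-c .\]
The next result produces such a $W$ from a space that contains many combinations of derivatives of evaluation.

\begin{proposition}
\label{prop-reduce}
Suppose $0<e<d$ and $H(e)\geq2(m+1)$, and put $\delta=2e(m+1)/H(e)$. Let $E\subset S_d^*\otimes\KK$ satisfy $u=\dim(E\cap P_m(d))>0$. Then $f$ has type
\[ \left(d-e,\ \frac{\dim E}{u},\ \frac{-\deg E+\delta\dim E}{u}\right). \]
\end{proposition}
\begin{proof}
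Define the \emph{order} of a form $G$ with coefficients in $\KK$ as follows. Freeze the coefficients at a general $z_0$, and take the order of vanishing along $f$ at $z_0$. Thus $G$ has order greater than $j$ exactly when it annihilates $P_j$. Orders add under multiplication. Differentiating the coefficients lowers a finite positive order by exactly one.

Let $V\subset S_e$ be a complement to the constant forms vanishing on $f$. Nonzero elements of $V\otimes\KK$ have finite order. Those of order greater than $m$ form a space of dimension at least $H(e)/2$ and degree at least $-e(m+1)$. Inside it, choose a nonzero subspace $A$ of least dimension with $\deg A\geq-\delta\dim A$. Then $\mu_{\min}(A)\geq-\delta$. Let $J>m$ be the least order of an element of $A$, and put $A_i=A^{(J-i)}$ for $0\leq i\leq m$. The least order of an element of $A_i$ is $i$, and $\mu_{\min}(A_i)\geq-\delta$ by Lemma \ref{lem-der}.

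Put $D=d-e$, $S=S_D\otimes\KK$ and $I=P_0(D)^\perp\subset S$. Let $i_1>\cdots>i_u$ be the indices $i\leq m$ at which $E\cap P_i(d)$ grows. Take general $g_l\in A_{i_l}$ and $s_l\in S$. We build a basis of $E^*=(S_d\otimes\KK)/E^\perp$ in $u$ steps.

At step $l$, add vectors $g_lv_{l,1},\dots,g_lv_{l,b_l}$ with $v_{l,j}\in I$, until we have a basis of the image of
\[ g_1S+\cdots+g_{l-1}S+g_lI .\]
Then add $g_ls_l$. This vector has order $i_l$, and all the earlier ones have greater order. So an element of $E\cap P_{i_l}(d)$ shows that it is independent of them. After step $u$, complete the basis with constant forms. Note that $\sum(b_l+1)\leq\dim E$.

Now view the determinant of this basis as a polynomial in the $g_l$, $v_{l,j}$ and $s_l$. The dimension of the displayed image is maximal for general $g_1,\dots,g_l$. Hence the determinant vanishes whenever some $s_l\in I$. Since $S/I=\OO(D)$, we obtain a nonzero bounded map
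\[ \OO(uD)\otimes\det E\longrightarrow\bigotimes_l\Big((A_{i_l}^*)^{\otimes(b_l+1)}\otimes\textstyle\bigwedge^{b_l}I^*\Big). \]
Lemma \ref{lem-tensor} gives random subspaces $G_l\subset I^*=S^*/P_0(D)$ with $\EE\dim G_l=b_l$ and
\[ uD+\deg E\leq\delta\dim E+\sum_l\EE\deg G_l .\]
The preimage of $G_l$ in $S^*$ has degree $\deg G_l-D$. Take $W$ to be this preimage, with $l$ chosen uniformly.
\end{proof}

\section{The Technique}
\label{sec-technique}
A \emph{pair} $(F,f)$ consists of $F\in S_d$ and an entire curve $f$ in $X_F$ or in $U_F$. It is \emph{algebraic} if $f$ lies on an algebraic curve of degree at most $d^N$. The \emph{codimension} of a set of pairs is the codimension in $S_d$ of the Zariski closure of the forms that occur. Both theorems follow from the next statement.

\begin{theorem}
\label{thm-tool}
For $0<\eta<1$ there are $d_0$ and $\kappa>0$, depending only on $\eta$, with the following property. Let $d\geq\max(d_0,n)$, and let $\BB$ be a nonempty set of pairs of codimension $s\leq\kappa d^2$.
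\begin{enumerate}
\item If no pair in $\BB$ is algebraic, then one of its curves has type $(D,n+\eta d,n+\eta d)$ with $(1-\eta)d\leq D\leq d$.
\item If every pair in $\BB$ is algebraic, then one of its curves has type $(d,n+s+2,n+2)$.
\end{enumerate}
\end{theorem}

Shrinking $\BB$, we assume that its forms are dense in an irreducible variety $\Sigma$ of codimension $s$. Each curve $f=(x_0:\cdots:x_N)$ lifts to a curve $(x:y)$ in $\PP^{N+1}$ with
\[ F(x)=y^d .\]
Here $y=0$ in the compact case, and $y$ is a root of the nowhere vanishing function $F(x)$ in the other case. The lift has height $1$, since $|y|\leq C\|x\|$. It lies on the cone over $M$, which has dimension $n+1$.

The second part of the theorem is the classical deformation argument.

\begin{proof}[Proof of Theorem \ref{thm-tool}(2)]
Each lift factors through a map $\phi$ of bounded degree from a smooth projective curve $C$ of genus at most one to the cone. The triples $(F,C,\phi)$ satisfying $F(x)=y^d$ are parameterized by a scheme of finite type, using the Legendre family in genus one. It has a smooth irreducible subvariety $Z$, submersive over the smooth locus of $\Sigma$, in which triples from $\BB$ are dense. Fix such a triple.

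Keeping $C$ fixed is at most one condition on tangent vectors to $Z$. So there are a subspace $S'\subset S_d$ of codimension at most $s+1$ and a linear map $G\mapsto\xi_G\in H^0(C,\phi^*T_{\PP^{N+1}})$ on $S'$ with
\[ G(x)+d(F-y^d)(\xi_G)=0 .\]
The induced bounded map $S'\otimes\KK\to(x:y)^*T_{\PP^{N+1}}$ has rank $\rho\leq n+1$, because the universal curve over $Z$ is smooth and maps to the cone. By the Euler sequence, its image has degree at most $\rho+1$. Hence its kernel has degree at least $-n-2$. The annihilator $W\subset S_d^*\otimes\KK$ of the kernel has the same degree, has dimension at most $n+s+2$, and contains $P_0(d)$.
\end{proof}

For the first part we need a generic member of $\BB$. Choose an ultrafilter on $\BB$ such that, for each proper closed subset of $\Sigma$, almost every $F$ lies outside it. Let $\Omega$ be the corresponding ultrapower of the field of meromorphic functions. This is a differential field. A finite system of algebraic differential equations and inequations holds in $\Omega$ exactly when it holds for almost every pair. The numbers $H(e)$, $e\leq d$, are the same for almost every pair.

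Choose coordinates so that $x_0,\dots,x_n$ define a finite map $M\to\PP^n$ and $x_0\not\equiv0$ for almost every pair. Normalize $x_0=1$. We obtain $x_1,\dots,x_N,y\in\Omega$ and a form $F$ whose coefficients are constants of $\Omega$, with
\[ \trdeg(\CC(F)/\CC)=\dim S_d-s .\]
Let $L\supset\CC$ be a field of constants in $\Omega$, of finite transcendence degree $\tau$. Let $L_j$ be generated over $L$ by the derivatives of $x$ and $y$ of order at most $j$. From now on in this section, $r$ is an integer such that
\begin{equation}
\label{eq-rows}
\trdeg(L_j/L)\leq(r-1)(j+1)\quad\text{for all }j .
\end{equation}
For example, we may take $L=\CC$ and $r=n+2$. Let $A$ be a form of degree $d$ with indeterminate coefficients, and write $P_j=P_j(d)$. The affine space $F+P_k^\perp$ is defined over $L_k$, by the equations $(A(x)-y^d)^{(i)}=0$ for $i\leq k$.

\begin{proposition}
\label{prop-aux}
Suppose that $k<H(d)$ and
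\begin{equation}
\label{eq-harm}
c\sum_{i=0}^k\frac1{d+i}>r\sum_{i=0}^k\frac1{1+i}.
\end{equation}
Then there are an integer $q\geq0$ and a nonzero $Q_0\in L_k[A]$ with the following properties. First, $Q_0$ vanishes to order $t>q/c$ along $F+P_k^\perp$. Second, there is a polynomial $Q$ over $L$, homogeneous of degree $q$ in the jet variables, such that
\[ Q\big(((\lambda x)^{(i)},(\lambda y)^{(i)})_{i\leq k};A\big)=\lambda^qQ_0(A) \]
for a differential indeterminate $\lambda$.
\end{proposition}
\begin{proof}
Let $R\subset L_k[\lambda,\dots,\lambda^{(k)}]$ be the $L$-algebra generated by the entries of $(\lambda x)^{(i)}$ and $(\lambda y)^{(i)}$ for $i\leq k$. Give these generators degree $1$ and weight $i$. The domain $R$ is graded by degree.

It is enough to find a nonzero element of $R_q[A]$ with the required vanishing. Indeed, the unipotent group of $k$-jets of functions with value $1$ acts by multiplying $\lambda$. The action on $R_q[A]$ is locally finite and preserves the vanishing condition. So we can then find a nonzero invariant solution, and an invariant has the form $\lambda^qQ_0$.

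Let $R_{q,w}$ be the span of the monomials of degree $q$ and weight at most $w$. For $0<v<1$ and $a\geq0$ put
\[ Z(a)=\sum_{q,w}\dim R_{q,w}\,v^{(1+a)q+w}. \]
We estimate $Z(a)/Z(0)$ in two ways.

Choose a term order on the generators that refines weight. The standard monomials form a finite disjoint union of sets, each consisting of one monomial times all monomials in some set $\sigma$ of generators. Each $\sigma$ is algebraically independent in $R$. By \eqref{eq-rows}, it has at most $r(i+1)$ elements of weight at most $i$. Its contribution to $(1-v)Z(a)$ is a power of $v$ times
\[ \prod_{\xi\in\sigma}\big(1-v^{1+a+\operatorname{wt}\xi}\big)^{-1}. \]
Comparing these contributions one at a time, and using that $a/(1+i)$ decreases with $i$, we get
\begin{equation}
\label{eq-lower}
\liminf_{v\to1}\frac{Z(a)}{Z(0)}\geq\prod_{i=0}^k\Big(1+\frac a{1+i}\Big)^{-r}.
\end{equation}

Now suppose that there is no solution. Put $\Phi_i=(A(\lambda x)-(\lambda y)^d)^{(i)}$ for $i\leq k$. These are affine linear functions of $A$ that cut out $F+P_k^\perp$. They are independent because $k<H(d)$. Extend them to affine coordinates over the fraction field of $R$. For a nonzero element of $R[A]$, let $\nu\in\mathbb N^{k+1}$ be the least exponent of $\Phi_0,\dots,\Phi_k$ that occurs, in the graded lexicographic order. This is a valuation, and $|\nu|$ is the order of vanishing.

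By assumption, $c|\nu|\leq q$ on $R_q[A]$. In particular $\nu$ is zero on $L[A]\setminus\{0\}$, so it filters the $L(A)$-vector spaces $R_{q,w}\otimes L(A)$. Let $g_{q,w}(\beta)$ be the dimension of the graded piece of value $\beta$, and put $g(\beta)=\sum_{q,w} g_{q,w}(\beta)v^{q+w}$. Then
\[ Z(0)=\sum_\beta g(\beta),\qquad Z(a)\leq\sum_\beta g(\beta)v^{ca|\beta|}. \]
Multiplication by $\Phi_i$ is injective on graded pieces. Hence $g(\beta+\mathbf e_i)\geq v^{d+i}g(\beta)$.

Consider a nonnegative summable sequence with $g_{b+1}\geq pg_b$, and set $g_{-1}=0$. For $0\leq\zeta\leq1$ we have
\[ (1-\zeta p)\sum g_b\zeta^b=\sum(g_b-pg_{b-1})\zeta^b\leq(1-p)\sum g_b .\]
Applying this to each coordinate of $\beta$ in turn gives
\[ \frac{Z(a)}{Z(0)}\leq\prod_{i=0}^k\frac{1-v^{d+i}}{1-v^{d+i+ca}} .\]
Let $v\to1$ and compare with \eqref{eq-lower}. We find
\[ \prod_{i=0}^k\Big(1+\frac{ca}{d+i}\Big)\leq\prod_{i=0}^k\Big(1+\frac a{1+i}\Big)^r \]
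for all $a\geq0$. The derivatives at $a=0$ contradict \eqref{eq-harm}.
\end{proof}

The genericity of $F$ enters in the next step. It forces the leading term of $Q_0$ at $F$ to depend on few variables.

\begin{proposition}
\label{prop-type}
Assume \eqref{eq-rows} and \eqref{eq-harm}. Let $j\geq0$, $m=k+j$ and $0<e<d$, and suppose $H(e)\geq2(m+1)$. Put
\[ b=\frac{s+\tau+r(m+1)}{j+1},\qquad\delta=\frac{2e(m+1)}{H(e)} .\]
Then almost every curve of $\BB$ has type $(d-e,b,c+\delta b)$.
\end{proposition}
\begin{proof}
Let $\mathfrak p_i\subset L_i[A]$ be the prime ideal of polynomials vanishing at $F$. Let $\NN_i\subset S_d^*\otimes\Omega$ be the span of their differentials at $F$. We are in characteristic zero, so
\[ \dim\NN_i=\dim S_d-\trdeg(L_i(F)/L_i)\leq s+\tau+r(i+1). \]
The derivatives of $A(x)-y^d$ show that $P_i\subset\NN_i$. Since $F$ is constant, differentiating coefficients sends $\mathfrak p_i$ into $\mathfrak p_{i+1}$. Thus $\NN_i^{(1)}\subset\NN_{i+1}$.

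Let $\theta$ be the lowest nonzero homogeneous term of $Q_0$ at $F$, and let $\mu\geq t$ be its degree. Expand $Q_0$ in regular parameters of the local ring at $\mathfrak p_k$. Their differentials at $F$ form a basis of $\NN_k$, so $\theta\in\Sym^\mu\NN_k$. The vanishing of $Q_0$ then gives
\[ \theta\in\Sym^tP_k\cdot\Sym^{\mu-t}\NN_k .\]
These statements for $i\leq m$, together with the identity for $Q$, hold for almost every pair. Fix such a pair. From here on all spaces are defined over its field $\KK$, and $Q$ and $F$ have complex coefficients.

The term $\theta$ defines a bounded map $\OO(-q)\to\NN_k^{\otimes\mu}$. To see that it is holomorphic, choose $\lambda$ so that $\lambda x$ is a reduced representation. To bound it at $z$, take $\lambda=1/x_i$ with $|x_i(z)|$ maximal, and argue as in Lemma \ref{lem-der}.

For $E\subset\NN_k$ put $\psi(E)=\deg E+c\dim(E\cap P_k)$. Since $ct>q$, Lemma \ref{lem-tensor} shows that some $E$ has $\psi(E)>0$. Choose one of least dimension. Then $\psi(E)\geq\psi(E')$ for all $E'\subset E$. Also $E\cap P_k\neq0$, because $\deg E\leq0$.

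Put $u_i=\dim(E^{(i)}\cap P_{k+i})$. For $1\leq i\leq j$, let $E_i$ be the kernel of the surjection $E\to E^{(i)}/E^{(i-1)}$ of Lemma \ref{lem-der}. This map sends $E\cap P_k$ into the image of $E^{(i)}\cap P_{k+i}$. Hence
\begin{align*}
\deg E^{(i)}-\deg E^{(i-1)}&\geq\deg E-\deg E_i,\\
u_i-u_{i-1}&\geq\dim(E\cap P_k)-\dim(E_i\cap P_k).
\end{align*}
So $\deg E^{(i)}+cu_i$ is nondecreasing in $i$, and $-\deg E^{(j)}<cu_j$.

A nonzero element of $P_k$ and its first $j$ derivatives are independent, since $m<H(d)$. Therefore $u_j\geq j+1$. Finally $E^{(j)}\subset\NN_m$, so $\dim E^{(j)}\leq bu_j$. Now apply Proposition \ref{prop-reduce} to $E^{(j)}$.
\end{proof}

To choose the parameters we need to know that $H$ grows at least quadratically.

\begin{lemma}
\label{lem-growth}
Suppose that $(F,f)$ is not algebraic. Then $H(e)\geq e^2/2$ for $e\leq d$. If $l,e$ are positive integers with $le\leq d$, then
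\[ H(le)\geq(H(e)-2)\binom{l-1}2 .\]
\end{lemma}
\begin{proof}
Consider the common zeros of the forms of degree $d$ that vanish on $f$, and let $Y$ be a component containing $f$. It has degree at most $d^N$ by B\'ezout's theorem, so $\dim Y\geq2$. Its Hilbert function agrees with $H$ up to degree $d$. This proves the first claim.

Use affine linear functions as local coordinates at a general point of $Y$. The leading exponents of forms of degree $e$ form a noncollinear set $\Delta$ with $H(e)$ elements, and $H(le)$ is at least the size of the $l$-fold sumset of $\Delta$. Project $\Delta$ generically to $\mathbb R^2$, and triangulate its convex hull using all its points as vertices. There are at least $H(e)-2$ triangles. The interior of the $l$th dilate of each contains at least $\binom{l-1}2$ points of the sumset, and these interiors are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tool}(1)]
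After rescaling $\eta$, it suffices to obtain type $(d-e,n+8\eta d,n+8\eta d)$ with $e=\lfloor\eta d\rfloor$. Put $\kappa=\eta^2/4$ and $B=\lceil1/\eta\rceil+2$. Throughout, $d$ is large in terms of $\eta$.

First suppose $H(e)\geq d^{B+2}$. Take
\[ L=\CC,\quad r=n+2,\quad k+1=d^B,\quad j+1=d^{B+1},\quad c=(1+2\eta)r .\]
The two sums in \eqref{eq-harm} are at least $(B-1)\log d$ and at most $1+B\log d$ respectively, so \eqref{eq-harm} holds. In Proposition \ref{prop-type} we get $b\leq n+5$ and $\delta\leq4\eta$. Thus $c+\delta b\leq n+8\eta d$.

Now suppose $H(e)<d^{B+2}$, and put $e_0=\lfloor d^{1/4}\rfloor$. After reordering, let $x_1,\dots,x_\rho$ be a maximal subset of $x_1,\dots,x_n$ satisfying no polynomial relation of degree at most $e_0$ over the constants of $\Omega$. Then
\[ \binom{e_0+\rho}{\rho}\leq H(e_0)<d^{B+2}, \]
so $\rho\leq4B+8$. Each remaining $x_i$ with $i\leq n$ satisfies a relation of degree at most $e_0$ with $x_1,\dots,x_\rho$. By the choice of $x_1,\dots,x_\rho$, this relation is a nontrivial equation for $x_i$. It has at most $(e_0+1)H(e_0)$ coefficients. Let $L$ be generated by all these coefficients. Every $x_i$ is algebraic over $L(x_1,\dots,x_\rho)$, so \eqref{eq-rows} holds with
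\[ r=\rho+2\leq4B+10,\qquad\tau\leq n(e_0+1)H(e_0). \]
Lemma \ref{lem-growth}, with $l=\lfloor e/e_0\rfloor$, gives $\tau/H(e)=O_\eta(d^{-1/4})$. Since $H(e)\geq e^2/2$, we get $s+\tau\leq H(e)$. Take
\[ k+1=d,\qquad j+1=\lfloor H(e)/4r\rfloor\geq d,\qquad c=2r(2+\log d). \]
Then \eqref{eq-harm} holds, and $m+1\leq2(j+1)\leq H(e)/2r$. In Proposition \ref{prop-type} we get $b\leq7r$ and $\delta\leq e/r$. Both $b$ and $c+\delta b$ are at most $8\eta d$.
\end{proof}

\section{Hyperbolicity}
\label{sec-hyp}
We use the criteria of Brody and Green \cite[Section 3.6]{Ko}. If $X_F$ contains no entire curve, then it is hyperbolic. If in addition $U_F$ contains none, then $U_F$ is hyperbolically embedded in $M$. It remains to see which types can occur.

\begin{lemma}
\label{lem-basic}
If $f$ has type $(D,b,c)$, then $D\leq b+c$.
\end{lemma}
\begin{proof}
Put $V_D=(S_D^*\otimes\KK)/P_0(D)$. The ideal of a point is generated by linear forms, so $V_D$ has a bounded injection into a direct sum of copies of $V_1$. Every subspace of $V_1$ has degree at most $1$. Hence $\deg G\leq\dim G$ for every $G\subset V_D$. For $G=W/P_0(D)$ this gives
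\[ D-c\leq\EE\deg G\leq\EE\dim G\leq b. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-any}]
Choose $\eta>0$ with $3\eta<\epsilon/(2+\epsilon)$, so that $d-2n>3\eta d$. Suppose the nonalgebraic pairs had codimension at most $\kappa d^2$. Theorem \ref{thm-tool}(1) and Lemma \ref{lem-basic} would give $(1-\eta)d\leq2n+2\eta d$, which is false. This proves the first statement.

Enlarge $d_0$ so that $\kappa d^2\geq d$ and $3\eta d>4$. If the algebraic pairs have codimension $s\leq\kappa d^2$, then Theorem \ref{thm-tool}(2) and Lemma \ref{lem-basic} give $d\leq2n+s+4$. So the set of all pairs has codimension at least $d-2n-4$, and the second statement follows.
\end{proof}

\section{Lines}
\label{sec-lines}
To reach the sharp bounds we study the case of near equality in Lemma \ref{lem-basic}. We show that $f$ then lies on a slowly moving line.

\begin{proposition}
\label{prop-line}
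Let $0<\eta\leq1/40$. Suppose that $f$ has type $(D,b,c)$ with $c\leq3D/4$ and $b+c\leq(1+\eta)D$. Then there is a two-dimensional subspace $\Gamma\subset\KK^{N+1}$ containing $\OO(-1)$ with $-\deg\Gamma\leq50\eta/D$.
\end{proposition}
\begin{proof}
With $G=W/P_0(D)\subset V_D$ as above, we have
\begin{equation}
\label{eq-near}
\EE\dim G\geq\EE\deg G\geq D/4,\qquad\EE(\dim G-\deg G)\leq\eta D .
\end{equation}
So $V_D$, and therefore $V_1$, has a subspace whose degree exceeds half its dimension. In $V_1$ such a subspace has dimension one. Write it as $\Gamma/\OO(-1)$. Its degree is $1-\gamma$, where $\gamma=-\deg\Gamma<1/2$.

Let $V'=\Sym^D\Gamma/P_0(D)\subset V_D$ and $\rho=\dim(G\cap V')$. The ideal of a line is generated by linear forms, so $V_D/V'$ has a bounded injection into a sum of copies of $\KK^{N+1}/\Gamma$. Subspaces of the latter have degree at most $\gamma$. Hence
\[ \deg\big(G/(G\cap V')\big)\leq\gamma(\dim G-\rho). \]
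Dualizing multiplication of binary forms gives a bounded injection
\[ V'\to(\Gamma/\OO(-1))\otimes\Sym^{D-1}\Gamma .\]
The Wronskian of binary forms is a $GL_2$-equivariant map
\[ \textstyle\bigwedge^\rho\Sym^{D-1}\Gamma\to\Sym^{\rho(D-\rho)}\Gamma\otimes(\det\Gamma)^{\rho(\rho-1)/2} \]
that kills no nonzero decomposable vector. Subspaces of symmetric powers of $\Gamma$ have nonpositive degree. It follows that
\[ \deg(G\cap V')\leq\rho(1-\gamma)-\gamma\rho(\rho-1)/2 .\]
Adding the two estimates gives
\[ \dim G-\deg G\geq\tfrac12(\dim G-\rho)+\tfrac12\gamma\rho^2 .\]
By \eqref{eq-near}, we first get $\EE\rho\geq D/4-2\eta D\geq D/5$. Then $\gamma(D/5)^2\leq\gamma\,\EE\rho^2\leq2\eta D$, as required.
\end{proof}

\begin{proposition}
\label{prop-contact}
Suppose that $M$ is cut out by equations of degree at most $d$. Let $(F,f)$ be a pair, and let $\Gamma\subset\KK^{N+1}$ be a two-dimensional subspace containing $\OO(-1)$ with $\gamma=-\deg\Gamma<1/(17d)$. Then for general $z$ the line $\Gamma(z)$ lies in $M$. It lies in $X_F$ if $f$ does. Otherwise it meets $X_F$ in at most two points.
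\end{proposition}
\begin{proof}
Take reduced entire representations $x$ of $f$ and $(p_{ij})$ of the Pl\"ucker point of $\Gamma$. Renumber so that $p_{01}\not\equiv0$. Then $p_{01}x=x_0\alpha+x_1\beta$, where $\alpha=(p_{i1})_i$ and $\beta=(p_{0i})_i$. So $u=(x_0:x_1)$ has height at least $1-\gamma$.

For a constant form $G$ of degree at most $d$, consider the binary form $G_\Gamma=G(t_0\alpha+t_1\beta)$. If it is nonzero, its coefficient vector has height at most $d\gamma$. Heights of polynomials add under multiplication, so the same holds for each factor. Since $1-\gamma>d\gamma$, the point $u$ is not a root. Thus $G(x)=0$ implies $G_\Gamma=0$. This proves the first two claims.

Suppose $f$ lies in $U_F$ and $F_\Gamma$ has three distinct roots $y_1,y_2,y_3$. They are meromorphic on a connected finite branched cover of $\CC$, which we take minimal. We divide characteristic and counting functions on this cover by its degree and by $T(r)$, and pass to the limit. Then $h(y_i)\leq d\gamma$.

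An irreducible factor of $F_\Gamma$ of degree $l$ has a discriminant of degree $2l-2$ in its coefficients. So the ramification count of its Riemann surface is at most $2d\gamma$. These normalized counts are subadditive under composita. Our cover therefore has ramification count $N_{\rm ram}\leq6d\gamma$.

Let $w$ be the cross-ratio of $u,y_1,y_2,y_3$. It takes the values $0,1,\infty$ only where two of the four points coincide. We have $F_\Gamma(x_0,x_1)=p_{01}^dF(x)$, and $F(x)$ has no zeros. So $u$ meets a root only over the zeros of $p_{01}$, which count for at most $\gamma$. Coincidences among the roots count for at most $6d\gamma$. The second main theorem for algebroid functions \cite{Se}, in which points are counted without multiplicity, gives
\[ h(w)\leq\sum_{a=0,1,\infty}\overline N(w,a)+N_{\rm ram}\leq\gamma+12d\gamma .\]
This is trivially true if $w$ is constant. Finally, $u$ is a multilinear function of $w,y_1,y_2,y_3$ in homogeneous coordinates. Thus $1-\gamma\leq h(u)\leq\gamma+15d\gamma$, which contradicts $17d\gamma<1$.
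\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Let $\BB$ consist of the following pairs: those with $f$ in $X_F$, where $X_F$ contains no line, and those with $f$ in $U_F$, where no line of $M$ meets $X_F$ in at most two points. We claim that $\BB$ is empty or has codimension greater than $d-2n+3$.

If not, then either its algebraic or its nonalgebraic pairs have codimension $s\leq d-2n+3$. Apply Theorem \ref{thm-tool} with $\eta=10^{-5}$, and recall that $2n\leq d+2$. In both cases, once $d$ exceeds an absolute constant, some curve of $\BB$ has a type $(D,b,c)$ with
\[ D\geq d/2,\qquad c\leq3D/4,\qquad b+c\leq(1+10^{-4})D .\]
Proposition \ref{prop-line} gives a moving line with $\gamma\leq1/(100d)$. Proposition \ref{prop-contact} now contradicts the definition of $\BB$. This proves the claim.

It remains to count lines. The lines of $M$ through a given point form a family of dimension at most $n-1$. So all the lines of $M$ form a family of dimension at most $2n-2$. Vanishing on a fixed line imposes $d+1$ conditions on $F$. Binary forms with at most two distinct roots form a variety of dimension $3$, so having such a restriction imposes $d-2$ conditions. The two resulting loci in $S_d$ have codimension at least $d-2n+3$ and $d-2n$ respectively. Together with the claim and the criteria of Brody and Green, this proves the theorem.
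\end{proof}

\end{document}
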